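\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\loc}{{\rm loc}}

\begin{document}

\title[Third Order Regularity and Fock Expansions]
{Sharp Third Order Regularity and Convergent Fock Expansions
for Many-Electron Wave Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is known that division by a universal factor makes Coulombic wave
functions $C^{1,1}$, and that no factor does better. We gain a further
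derivative by changing coordinates as well. Every local solution has the
form $\psi=\F\cdot(\phi\circ\Phi)$, where $\phi$ has locally bounded third
derivatives, and the factor $\F$ and the diffeomorphism $\Phi$ are
independent of $\psi$ and of the energy. This regularity is optimal for
every molecule. We also describe $\psi$ to all orders around an arbitrary
point, however many particles meet there: it is an analytic function of $r$
and $r^2\ln r$, where $r$ is the distance to the point. In particular, every
eigenfunction of an $N$-electron atom is the sum of its Fock series on the
whole configuration space.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and results}
Consider $N$ electrons moving in the field of $L$ nuclei, which have positive
charges $\mathbf Z=(Z_1,\dots,Z_L)$ and sit at distinct points
$X_1,\dots,X_L\in\R^3$. With $n=3N$ and $x=(x_1,\dots,x_N)\in\R^n$, the
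Hamiltonian is
\begin{equation*}
 H=-\Delta+V,\qquad
 V=-\sum_{j=1}^N\sum_{\ell=1}^L\frac{Z_\ell}{|x_j-X_\ell|}
   +\sum_{1\le i<j\le N}\frac1{|x_i-x_j|}.
\end{equation*}
Let $\Sigma_a$ run through the affine subspaces $\{x_j=X_\ell\}$ and
$\{x_i=x_j\}$, all of codimension three. Let $\Sigma$ be their union and $d_a$
the distance to $\Sigma_a$. Then
\[
 V=\sum_a\frac{q_a}{d_a},
\]
with $q_a=-Z_\ell$ in the first case and $q_a=2^{-1/2}$ in the second. We study
the equation
\begin{equation}\label{S}
 H\psi=E\psi\quad\text{in }\Omega,\qquad E\in\R,\quad\Omega\subseteq\R^n\text{ open}.
\end{equation}
By a solution we mean a distributional solution in $W^{1,2}_\loc(\Omega)$.
This includes all eigenfunctions. No symmetry is assumed.

Solutions are real analytic off $\Sigma$, and Kato \cite{Kato} showed that
they are locally Lipschitz everywhere. Their leading singularities were
analysed in \cite{HHS,HHO}. Fournais, M.~and T.~Hoffmann-Ostenhof and
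{\O}stergaard S{\o}rensen then proved \cite[Theorem 1.1]{FHHS} that
\begin{equation}\label{old}
 \psi=e^{F_2+F_3}\phi_3,\qquad\phi_3\in C^{1,1}(\Omega),
\end{equation}
where $F_2=\frac12\sum_aq_ad_a$ and
\[
 F_3=\frac{2-\pi}{12\pi}\sum_\ell\sum_{i<j}Z_\ell\,
 (x_i-X_\ell)\cdot(x_j-X_\ell)\,\ln\big(|x_i-X_\ell|^2+|x_j-X_\ell|^2\big).
\]
They also showed that no universal factor, that is, no factor independent of
$\psi$ and $E$, gives a better result.

Later work has complemented \eqref{old} in several ways. Where only two
particles meet, $\psi=\psi^{(1)}+d_a\psi^{(2)}$ with real analytic
$\psi^{(1)},\psi^{(2)}$ \cite{FHHS2}. Derivatives of all orders obey weighted
estimates, which degenerate at $\Sigma$ \cite{FS,AMN}. After division by a
cut-off factor, eigenfunctions lie in the spectral Barron spaces of order
$s<2$, and again no universal factor improves this \cite{Ehr,MY}. To our
knowledge, no universal representation valid on all of $\Sigma$ has gone
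beyond two derivatives.

The obstruction found in \cite{FHHS} is that a quotient of two solutions need
not be $C^2$. Our first result says that this defect is the same for all
quotients, so that a single change of coordinates removes it. For a large
number $\mu$ we define a function $\F$ and a map $\Phi:\R^n\to\R^n$ by
\begin{equation}\label{def}
 (H+\mu^2)\F=\mu^2,\qquad (H+\mu^2)(\F\Phi)=\mu^2x .
\end{equation}
Informally, $\mu^{-2}\F(x)$ is the total mass of the Green function
$(H+\mu^2)^{-1}(x,\cdot)$, and $\Phi(x)$ is its barycentre.

\begin{thm}\label{main}
Fix $\mu\ge\mu_0$, where $\mu_0$ depends only on $N$ and $\mathbf Z$. Then
\eqref{def} has exactly one solution in $W^{1,2}_\loc(\R^n)$ with $\F$ and
$\Phi-x$ bounded. The function $\F$ is Lipschitz with $\frac12\le\F\le2$, and
$\Phi$ is a $C^{1,1}$-diffeomorphism of $\R^n$. Every solution of \eqref{S}
has the representation
\begin{equation}\label{rep}
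 \psi=\F\cdot(\phi\circ\Phi)\qquad\text{with}\qquad\phi\in C^{2,1}(\Phi(\Omega)).
\end{equation}

This is optimal. Let $U$ be an open set which meets $\Sigma$, let
$\widetilde\F$ be any function on $U$, and let $\widetilde\Phi$ be a locally
Lipschitz homeomorphism of $U$ onto an open subset of $\R^n$. Then for every
$E$ there is a solution of \eqref{S}, in some $\Omega\subseteq U$, which is
not of the form $\widetilde\F\cdot(\widetilde\phi\circ\widetilde\Phi)$ with
$\widetilde\phi\in C^3$.
\end{thm}

\begin{rem}\
\begin{enumerate}[\rm (i)]
\item Near any point there is a positive solution (Lemma~\ref{local}).
Comparing \eqref{old} and \eqref{rep} for this solution shows that
$e^{-F_2-F_3}\F\in C^{1,1}(\R^n)$. So $\F$ has the same leading singularities
as $e^{F_2+F_3}$, and \eqref{rep} splits the remainder $\phi_3$ further, into
universal objects and a function with one more derivative. We do not use
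\eqref{old} in the proofs.
\item Unlike $F_2$ and $F_3$, the pair $\F,\Phi$ is not given in closed form.
It is given by geometrically convergent series of explicit integrals, see
Appendix~\ref{appA}.
\item By uniqueness, $\F$ is invariant under permutations of the electrons and
$\Phi$ commutes with them. Hence $\phi$ has the same permutation symmetry as
$\psi$.
\item In many-body computations $\F$ would be called a Jastrow factor and
$\Phi$ a backflow transformation \cite{FC,LR}. The use of an auxiliary
equation to find coordinates which absorb a rough first order term is due to
Zvonkin \cite{Zv}, and is akin to the use of harmonic coordinates \cite{DK}.
Up to a constant, $\F$ is the landscape function \cite{FM} of $H+\mu^2$.
These ideas, with Schauder theory, lead to $C^{2,\alpha}$ for $\alpha<1$. The
endpoint needs a cancellation, which is the content of Theorem~\ref{abstract}.
\end{enumerate}
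\end{rem}

The optimality rests on the following observation.

\begin{lem}\label{quot}
Let $\widetilde\F,\widetilde\Phi$ be as in Theorem~\ref{main}. Suppose that
near $x_0\in U$ the real functions $\psi_0>0$, $\psi_1,\dots,\psi_n$ and $\psi$
are all of the form $\widetilde\F\cdot(\widetilde\phi\circ\widetilde\Phi)$ with
$\widetilde\phi\in C^3$. If $Y=(\psi_1,\dots,\psi_n)/\psi_0$ is $C^1$ with
$Y(x_0)=0$ and $DY(x_0)=I$, then $(\psi/\psi_0)\circ Y^{-1}$ is $C^3$ near $0$.
\end{lem}
\begin{proof}
We have $Y=\Theta\circ\widetilde\Phi$ and $\psi/\psi_0=h\circ\widetilde\Phi$
with $\Theta,h\in C^3$. For $y=\widetilde\Phi(x)$ near
$y_0=\widetilde\Phi(x_0)$,
\[
 |\Theta(y)|=|Y(x)|\ge\tfrac12|x-x_0|\ge c\,|y-y_0|,\qquad c>0.
\]
So $D\Theta(y_0)$ is invertible, and
$(\psi/\psi_0)\circ Y^{-1}=h\circ\Theta^{-1}$ is $C^3$.
\end{proof}

For $H=-\Delta-Z/|x|$ on $\R^3$, bound states already give a counterexample to
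$C^3$. In Cartesian components, take $\psi_0=e^{-Z|x|/2}$,
$\psi_i=x_ie^{-Z|x|/4}$ and $\psi=x_1x_2e^{-Z|x|/6}$. Then $Y=xe^{Z|x|/4}$ and
\[
 \psi/\psi_0=Y_1Y_2\,e^{-Z|x|/6}=Y_1Y_2-\tfrac Z6\,Y_1Y_2|Y|+O(|Y|^4).
\]
The term of order three is not a polynomial in $Y$. The general case is
treated in subsection~\ref{optimal}.

Since $\F$ and $\Phi$ are controlled on all of $\R^n$, no cut-off is needed to
obtain an \emph{a priori} estimate.

\begin{thm}\label{apriori}
For $0<R<R'$ there is a constant $C=C(N,\mathbf Z,\mu,E,R,R')$ such that, for
every $x_0\in\R^n$ and every solution $\psi$ in $B(x_0,R')$,
\[
 \sum_{|\gamma|\le3}\|(\partial^\gamma\phi)\circ\Phi\|_{L^\infty(B(x_0,R))}
 \le C\,\|\psi\|_{L^\infty(B(x_0,R'))}.
\]
\end{thm}

The second order cusp conditions of \cite{FHHS} determine the second
derivatives of $\psi$ up to bounded terms. We can now determine those of
$\psi/\F$ up to Lipschitz terms.

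\begin{cor}
Let $\Gamma_{ij}=(D\Phi)^{-1}\partial_i\partial_j\Phi\in L^\infty(\R^n;\R^n)$.
For every solution of \eqref{S},
\[
 (\partial_i\partial_j-\Gamma_{ij}\cdot\nabla)(\psi/\F)\in C^{0,1}(\Omega),
 \qquad 1\le i,j\le n .
\]
\end{cor}
\begin{proof}
By the chain rule this function equals
$\partial_i\Phi\cdot(D^2\phi\circ\Phi)\,\partial_j\Phi$.
\end{proof}

Theorem~\ref{main} is the limit of what a factor and a Lipschitz change of
coordinates can achieve. To describe the singularities of all higher orders we
expand around a point. Fock \cite{Fock} proposed that the eigenfunctions of
helium are series in $r$ and $\ln r$, where $r^2=|x_1|^2+|x_2|^2$, and Demkov
and Ermolaev \cite{DE} extended the formal construction to more particles.
Following work of Macek \cite{Mac}, Morgan \cite{Mor} proved that the helium
equation has, for every $E$, infinitely many $S$-state solutions given by
everywhere convergent series of this kind. He left open whether the
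eigenfunctions are among them; see also \cite[Section 1.1]{FHSS}. We know of no
later solution of this problem. Our second main result settles it, for any
number of particles.

\begin{thm}\label{fock}
Let $\psi$ solve \eqref{S} in $B(x_0,R)$, where $0<R\le\infty$, and assume that
every $\Sigma_a$ which meets this ball contains $x_0$. Then there are Lipschitz
functions $\psi_{k,p}$ on $\Sp^{n-1}$ such that
\begin{equation}\label{series}
 \psi(x_0+r\omega)=\sum_{k=0}^\infty\sum_{p=0}^{\lfloor k/2\rfloor}
 r^k(\ln r)^p\,\psi_{k,p}(\omega),\qquad 0<r<R,\quad\omega\in\Sp^{n-1},
\end{equation}
and such that for all $\rho\in(0,R)$ and $\sigma>0$,
\begin{equation}\label{coeff}
 \|\psi_{k,p}\|_{C^{0,1}(\Sp^{n-1})}\le C(\psi,\rho,\sigma)\,\rho^{-k}\sigma^{-p}.
\end{equation}
The coefficients are unique, and $\psi_{2p,p}$ is a spherical harmonic of
degree $2p$.

In particular, for an atom with its nucleus at $x_0$ (that is, $L=1$ and
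$x_0=(X_1,\dots,X_1)$), every eigenfunction is given by \eqref{series} for all
$r>0$.
\end{thm}

\begin{rem}\
\begin{enumerate}[\rm (i)]
\item By \eqref{coeff}, $\Psi(\zeta,\eta)=\sum\psi_{k,p}\,\zeta^{k-2p}\eta^p$ is
holomorphic on $\{|\zeta|<R\}\times\C$, with values in $C^{0,1}(\Sp^{n-1})$, and
\[
 \psi(x_0+r\,\cdot)=\Psi(r,r^2\ln r).
\]
So \eqref{series} converges absolutely and uniformly for $0<r\le\rho<R$.
\item The hypothesis holds at every point of $\Omega$ if $R$ is small. The
functions $F_2$ and $F_3$ in \eqref{old} account for the first two singular
terms, $\psi_{1,0}$ and $\psi_{2,1}$. The constant in \eqref{coeff} is not
claimed to be uniform in $x_0$, and Theorem~\ref{fock} does not replace
Theorem~\ref{main}.
\end{enumerate}
\end{rem}

\subsection{Organisation of the paper}
Section~\ref{ell} recalls standard elliptic estimates and proves the endpoint
estimate, Theorem~\ref{abstract}. Theorems~\ref{main} and \ref{apriori} are
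proved in Section~\ref{proofs}, and Theorem~\ref{fock} in
Section~\ref{fockproof}. The pair $\F,\Phi$ is constructed in
Appendix~\ref{appA}. Appendix~\ref{appB} contains a bound on spherical
harmonics which is needed in Section~\ref{fockproof}.

\subsection{Notation}
The letter $C$ stands for constants which may differ between occurrences.
$B(x,r)$ is an open ball in $\R^n$ and $B_r=B(0,r)$. From now on, subscripts on
points and maps denote Cartesian components in $\R^n$. Membership of
$C^{k,\alpha}(\Omega)$ is meant locally, whereas
$\|\cdot\|_{C^{k,\alpha}(U)}$ is the usual norm over all of $U$. Recall that
$C^{k,1}=W^{k+1,\infty}_\loc$. We write $\Delta_b=\Delta+b\cdot\nabla$, and
$M:M'=\sum M_{ij}M'_{ij}$ for matrices.

For a fixed $a$, $z'\in\R^3$ denotes the component of $z\in\R^n$ orthogonal to
$\Sigma_a$. Thus $d_a(x+z)=|p+z'|$ for some $p\in\R^3$ with $|p|=d_a(x)$. We have
$\Delta d_a=2/d_a$ and $\Delta d_a^3=12d_a$.

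We put $\Sp=\Sp^{n-1}$ and $\kappa=(n-2)/2>0$. The nonnegative Laplace--Beltrami
operator on $\Sp$ is $\mathcal L^2$. It equals $l(l+2\kappa)$ on the spherical
harmonics of degree $l$, and $\Pi_l$ is the orthogonal projection onto these.

\section{Elliptic regularity}\label{ell}
\subsection{Known results}
The following facts are taken from
\cite[Corollary 6.3, Theorems 9.9, 9.11 and 9.19]{GT}.

\begin{prop}\label{known}
Let $U'\Subset U\subset\R^n$ be bounded open sets.
\begin{enumerate}[\rm (i)]
\item If $u\in W^{1,2}_\loc(U)$ solves $\Delta_bu+cu=f$ with bounded, possibly
complex, $b,c,f$, then $u\in W^{2,p}_\loc(U)$ for all $p<\infty$, and
\[
 \|u\|_{C^{1,1/2}(U')}\le C\big(\|u\|_{L^2(U)}+\|f\|_{L^\infty(U)}\big).
\]
\item Suppose that $u\in W^{2,p}_\loc(U)$ for all $p<\infty$ and that
$G:D^2u+\beta\cdot\nabla u+cu=0$, where $G,\beta,c$ are real, bounded and
Lipschitz, and $G\ge\frac14I$. Then $u\in W^{3,p}_\loc(U)$ for all $p<\infty$,
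and
\[
 \|u\|_{C^{2,1/2}(U')}\le C\|u\|_{L^\infty(U)}.
\]
\item The Newton potential $w$ of $f\in L^2(U)$ satisfies
$\|D^2w\|_{L^2(\R^n)}=\|f\|_{L^2(U)}$.
\end{enumerate}
The constants depend only on $n$, the diameter of $U$, the distance from $U'$
to $\partial U$, and the stated bounds on the coefficients.
\end{prop}

Part (i) follows from the $L^p$-estimates for $\Delta$ by moving the lower order
terms to the right hand side and iterating with Sobolev's inequality. This is
why complex coefficients are allowed.

\subsection{New results}
A bounded Laplacian does not imply bounded second derivatives. In
\cite[Theorem 2.6]{FHHS} it is shown that it does for certain right hand sides
of product form, and the application there uses that $\nabla d_a$ is odd about
points of $\Sigma_a$. We need to use such an estimate twice in succession.
For this we introduce a space which records approximate oddness and which is
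inherited by the second derivatives of the solution.

\begin{defn}
For a function $g$ on $\R^n$ let $g_x(z)=\frac12\big(g(x+z)+g(x-z)\big)$ be its
even part about $x$. Put
\[
 \osc(h,r)=\inf_c\Big(\frac1{|B_r|}\int_{B_r}|h-c|^2\Big)^{1/2},
\]
where $c$ runs over constants. Let $\D$ be the space of $g\in L^\infty(\R^n)$
with
\[
 \|g\|_\D=\|g\|_{L^\infty}+\sup_{x\in\R^n}\sum_{j=0}^\infty\osc(g_x,2^{-j})<\infty .
\]
The same notation is used for vector and matrix valued functions.
\end{defn}

\begin{lem}\label{module}
{\rm (i)} $\|fg\|_\D\le C\|f\|_{C^{0,1/2}(\R^n)}\|g\|_\D$. In particular, $\D$
contains the bounded Lipschitz functions.

{\rm (ii)} $\nabla d_a\in\D$, with a norm bounded in terms of $n$.
\end{lem}
\begin{proof}
Part (i) follows from
$|(fg)_x(z)-f(x)g_x(z)|\le|z|^{1/2}\|f\|_{C^{0,1/2}}\|g\|_{L^\infty}$.

For (ii), write $\nabla d_a(x+z)=e(p+z')$ with $e(w)=w/|w|$. If $p=0$, the even
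part vanishes. Otherwise $|e(w)-e(\tilde w)|\le2|w-\tilde w|/|\tilde w|$ gives
\[
 |e(p\pm z')-e(p)|\le\frac{2|z'|}{|p|},\qquad
 |e(p\pm z')\mp e(z')|\le\frac{2|p|}{|z'|}.
\]
Since $z'\in\R^3$, the mean of $|z'|^{-2}$ over $B_r$ is $Cr^{-2}$. Hence
\[
 \osc((\nabla d_a)_x,r)\le C\min\{r/|p|,\,|p|/r\}.
\]
The sum over $r=2^{-j}$ is bounded independently of $p$.
\end{proof}

\begin{thm}\label{abstract}
Let $B$ be a ball, $\chi\in C_0^\infty(B)$ and $b\in\D$. Suppose that
$v\in W^{2,2}_\loc(B)$ solves $\Delta_bv=f$, that
$\|v\|_{C^{1,1/2}(B)}<\infty$, and that $\chi f\in\D$. Then $D^2(\chi v)\in\D$ and
\[
 \|D^2(\chi v)\|_\D\le C\big(\|v\|_{C^{1,1/2}(B)}+\|\chi f\|_\D\big),
\]
where $C$ depends only on $n$, the radius of $B$, $\|\chi\|_{C^3}$ and
$\|b\|_\D$.
\end{thm}

\subsection{Proof of Theorem~\ref{abstract}}
The proof is Campanato's iteration under a Dini condition on mean oscillations,
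as in \cite{DoK}, applied to the even part only. Let $u=\chi v$. By
Lemma~\ref{module},
\[
 g:=\Delta u=\chi f-b\cdot\chi\nabla v+2\nabla\chi\cdot\nabla v+v\Delta\chi
\]
lies in $\D$, with norm at most $C(\|v\|_{C^{1,1/2}(B)}+\|\chi f\|_\D)$. It
remains to show that $\|D^2u\|_\D\le C\|g\|_\D$.

Fix $x$ and put $h=(D^2u)_x=D^2(u_x)$. Note that $\Delta u_x=g_x$. Given
$r\le1$, let $c$ be the mean of $g_x$ on $B_r$, and let $w$ be the Newton
potential of $(g_x-c)1_{B_r}$. Then $k=h-D^2w$ is harmonic in $B_r$. Homogeneous
harmonic polynomials of different degrees are orthogonal on balls centred at
$0$, so $\osc(k,r/2)\le\frac12\osc(k,r)$. By Proposition~\ref{known}(iii), the
root mean square of $D^2w$ on $B_r$ is at most $\osc(g_x,r)$. Therefore
\[
 \osc(h,r/2)\le\tfrac12\osc(h,r)+(\tfrac12+2^{n/2})\osc(g_x,r).
\]
Summing over $r=2^{-j}$ and absorbing the first term on the right, we get
\begin{equation}\label{sum}
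 \sum_{j\ge0}\osc(h,2^{-j})\le2\osc(h,1)+C\|g\|_\D\le C\|g\|_\D .
\end{equation}
In the last step we used $\|D^2u\|_{L^2}=\|g\|_{L^2}\le C\|g\|_{L^\infty}$, which
holds because $u$ is supported in $B$.

Let $m_j$ be the mean of $h$ on $B_{2^{-j}}$. Then $|m_0|\le C\|g\|_{L^\infty}$ and
$|m_{j+1}-m_j|\le2^{n/2}\osc(h,2^{-j})$. So $|m_j|\le C\|g\|_\D$ for all $j$. But
$m_j$ is also the mean of $D^2u$ on $B(x,2^{-j})$. By Lebesgue's differentiation
theorem, $\|D^2u\|_{L^\infty}\le C\|g\|_\D$. Together with \eqref{sum} this
proves the theorem.\qed

\section{Proofs of Theorems~\ref{main} and \ref{apriori}}\label{proofs}
\subsection{Proof of the representation and of Theorem~\ref{apriori}}
The next lemma is proved in Appendix~\ref{appA}.

\begin{lem}\label{constr}
For $\mu\ge\mu_0(N,\mathbf Z)$, \eqref{def} has exactly one solution in
$W^{1,2}_\loc$ with $\F$ and $\xi=\Phi-x$ bounded. It is real and has the
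following properties, all norms being bounded in terms of $N,\mathbf Z,\mu$.
\begin{enumerate}[\rm (i)]
\item $\frac12\le\F\le2$ and $b:=2\nabla\F/\F\in\D$. Near a point which lies on
exactly one $\Sigma_a$, the field $b-q_a\nabla d_a$ is continuous.
\item $|D\xi|\le\frac12$ in operator norm, and $D^2\xi\in\D$.
\item $\Delta_b\Phi=\mu^2\xi/\F$, and
$(H+\mu^2)(\F u)=\mu^2u-\F\Delta_bu$ for $u\in W^{1,2}_\loc$.
\end{enumerate}
\end{lem}

By (ii) and the contraction principle, $\Phi$ is a diffeomorphism of $\R^n$,
and both $D\Phi$ and $J=(D\Phi)^{-1}$ are bounded and Lipschitz. So composition
with $\Phi$ or $\Phi^{-1}$ preserves $W^{2,p}_\loc$, and the chain rule holds
almost everywhere.

By (iii), $\psi$ is a solution if and only if $u=\psi/\F$ satisfies
\begin{equation}\label{ueq}
 \Delta_bu+cu=0,\qquad c=E+\mu^2-\mu^2/\F .
\end{equation}
By Proposition~\ref{known}(i), $u\in W^{2,p}_\loc$ for all $p<\infty$. In
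particular $\psi$ is locally Lipschitz.

Put $G=D\Phi\,D\Phi^T\ge\frac14I$ and $\beta=\mu^2\xi/\F$. For
$h\in W^{2,p}_\loc$ the chain rule and (iii) give
\begin{equation}\label{chain}
 \Delta_b(h\circ\Phi)=G:(D^2h\circ\Phi)+\beta\cdot(\nabla h\circ\Phi).
\end{equation}
The point of the construction is that the discontinuous coefficient $b$ does
not appear on the right. Indeed, $G,\beta,c$ are bounded and Lipschitz, and
moreover
\begin{equation}\label{inD}
 \partial_mG,\ \partial_m\beta,\ \partial_mc\in\D,\qquad m=1,\dots,n.
\end{equation}
This follows from Lemma~\ref{module}(i). The entries of $\partial_mG$ are sums of
products of entries of $D^2\xi$ and $D\Phi$, while
$\partial_m\beta=\mu^2(\partial_m\xi-\frac12b_m\xi)/\F$ and
$\partial_mc=\mu^2b_m/(2\F)$.

Let $\phi=u\circ\Phi^{-1}$, and let a tilde denote composition with $\Phi^{-1}$.
By \eqref{ueq} and \eqref{chain},
\begin{equation}\label{phieq}
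 \widetilde G:D^2\phi+\widetilde\beta\cdot\nabla\phi+\widetilde c\,\phi=0
 \quad\text{in }\Phi(\Omega).
\end{equation}
Suppose $B(x_0,R')\subseteq\Omega$. Put $B=B(x_0,(R+R')/2)$ and
$m_\psi=\|\psi\|_{L^\infty(B(x_0,R'))}$, which we may assume finite.
Proposition~\ref{known}(ii) gives $\phi\in W^{3,p}_\loc$ and
\begin{equation}\label{schauder}
 \|\phi\|_{C^{2,1/2}(\Phi(B))}\le Cm_\psi .
\end{equation}
Here and below the constants are independent of $x_0$.

Now differentiate \eqref{phieq} in the $k$-th variable, compose with $\Phi$, and
use \eqref{chain} for $h=\partial_k\phi$. The function
$v=(\partial_k\phi)\circ\Phi\in W^{2,p}_\loc$ then satisfies $\Delta_bv=f$, where
\[
 f=-cv-\sum_mJ_{mk}\Big[\partial_mG:(D^2\phi\circ\Phi)
   +\partial_m\beta\cdot(\nabla\phi\circ\Phi)+(\partial_mc)\,u\Big].
\]
By \eqref{inD} and \eqref{schauder}, each term of $f$ is an element of $\D$
multiplied by a function whose $C^{0,1/2}(B)$-norm is at most $Cm_\psi$. Choose
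$\chi\in C_0^\infty(B)$ equal to $1$ on $B(x_0,R)$, as a translate of a fixed
function. Then $\|\chi f\|_\D\le Cm_\psi$. Also
$\|v\|_{C^{1,1/2}(B)}\le Cm_\psi$, by \eqref{schauder}. Theorem~\ref{abstract}
yields
\[
 \|D^2v\|_{L^\infty(B(x_0,R))}\le Cm_\psi .
\]
Since $\partial_k\phi=v\circ\Phi^{-1}$, and $\Phi^{-1}$ has bounded first and
second derivatives, the third derivatives of $\phi$ are bounded by $Cm_\psi$ on
$\Phi(B(x_0,R))$. This proves Theorem~\ref{apriori} and \eqref{rep}.\qed

\subsection{Proof of the optimality}\label{optimal}
\begin{lem}\label{local}
Given $E$ and $x_0$, there are real solutions $\psi_0>0$, $\psi_1,\dots,\psi_n$
near $x_0$ such that $Y=(\psi_1,\dots,\psi_n)/\psi_0$ is $C^{1,1}$, with
$Y(x_0)=0$ and $DY(x_0)=I$.
\end{lem}
\begin{proof}
In the variable $z=(x-x_0)/\varepsilon\in B_1$, the lower order coefficients of
\eqref{ueq} are $O(\varepsilon)$ in $L^\infty$. The Newton potential is bounded
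from $L^\infty(B_1)$ to $C^1(\overline{B_1})$. So for small $\varepsilon$ a Neumann
series produces solutions $u_0=1+O(\varepsilon)$ and $u_i=z_i+O(\varepsilon)$ in
$C^1(\overline{B_1})$. Fix such an $\varepsilon$, multiply by $\F$, and take linear
combinations to normalise $Y$. The regularity of $Y$ follows from \eqref{rep}.
\end{proof}

Suppose that all local solutions with energy $E$ had a representation with
$\widetilde\phi\in C^3$. Points lying on exactly one $\Sigma_a$ are dense in
$\Sigma$, so $U$ contains such a point. Choose orthonormal coordinates $z$
centred there with $d:=d_a=|z'|$ and $z'=(z_1,z_2,z_3)$. Write $q=q_a\ne0$.

Take $\psi_0$ and $Y$ from Lemma~\ref{local}. Then $\Delta_{b_0}Y=0$ with
$b_0=2\nabla\psi_0/\psi_0$. Since $\psi_0/\F$ is $C^1$, Lemma~\ref{constr}(i) shows
that $b_1=b_0-q\nabla d$ is continuous near $0$. Put $G_0=DY\,DY^T$. This matrix
is Lipschitz and $G_0(0)=I$. As in \eqref{chain}, if $f\in C^2$ satisfies
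\begin{equation}\label{feq}
 G_0:(D^2f\circ Y)=0,
\end{equation}
then $\psi_0\cdot(f\circ Y)$ is a solution of \eqref{S}.

There is a real solution $f$ of \eqref{feq} near $0$ whose Hessian $M=D^2f(0)$
has $M_{12}\ne0$. To see this, solve the Dirichlet problem for the operator
$G_0(Y^{-1}(\varepsilon y)):D^2$ on $B_1$, with boundary values $y_1y_2$. The
coefficients are $I+O(\varepsilon)$ in $C^{0,1/2}$. By the maximum principle and
Schauder theory \cite[Theorems 3.7, 6.6 and 6.14]{GT}, the solution is
$y_1y_2+O(\varepsilon)$ in $C^{2,1/2}$. Now fix a small $\varepsilon$ and scale back.

By Lemma~\ref{quot}, $f$ is $C^3$ near $0$. Expanding \eqref{feq} at $0$ gives
\begin{equation}\label{lin}
 (G_0(z)-I):M=-\nabla\Delta f(0)\cdot z+o(|z|).
\end{equation}

We compute the left hand side by rescaling. The maps
$\eta_\varepsilon(z)=\varepsilon^{-2}(Y(\varepsilon z)-\varepsilon z)$ vanish at $0$
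together with their first derivatives, and their second derivatives are
uniformly bounded. Along a sequence $\varepsilon\to0$ they converge in
$C^1_\loc(\R^n)$ to a map $\eta$ with $|\eta(z)|\le C|z|^2$. From
$\Delta\eta_\varepsilon(z)=-DY(\varepsilon z)\,b_0(\varepsilon z)$ we obtain
$\Delta\eta=-q\nabla d-b_1(0)$. Thus $\eta+\frac q{12}\nabla d^3$ has constant
Laplacian and at most quadratic growth. By Liouville's theorem it is a
polynomial of degree at most two. Along the same sequence,
\[
 \varepsilon^{-1}\big(G_0(\varepsilon z)-I\big)\to D\eta+D\eta^T
 =-\tfrac q6D^2d^3+\text{an affine function of }z.
\]
Hence \eqref{lin} shows that $M:D^2d^3$ is affine. It is also even and
homogeneous of degree one, so it vanishes. If $M'$ is the upper left
$3\times3$ block of $M$, then
\[
 M:D^2d^3=3|z'|\operatorname{tr}M'+3\,\frac{z'\cdot M'z'}{|z'|}.
\]
So $M'$ is a multiple of the identity, which contradicts $M_{12}\ne0$. The proof
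of Theorem~\ref{main} is complete.\qed

\section{Proof of Theorem~\ref{fock}}\label{fockproof}
We continue $\psi$ to complex values of $r$ and study what happens when $r$ goes
once around the origin. Two classical ideas are involved. An elliptic equation
becomes hyperbolic in an imaginary direction \cite[Chapter 16]{Gar}, and
solutions at a regular singular point are described by the logarithm of the
monodromy \cite[Chapter 4]{CL}. The main step, Lemma~\ref{mono}, is to show that
the spectrum of the monodromy is $\{1\}$ at every radius. We take $x_0=0$.

\subsection{The radial equation}
Let $\mathcal A_0=\{a:0\in\Sigma_a\}$. For $0<\zeta<R$ and $\omega\in\Sp$ write
\[
 W(\zeta):=\zeta^2\big(V(\zeta\omega)-E\big)=\zeta v+\zeta^2U(\zeta),
 \qquad v(\omega)=\sum_{a\in\mathcal A_0}\frac{q_a}{d_a(\omega)}.
\]
The function $v$ is even. Multiplication by $v$ is bounded from $W^{1,2}(\Sp)$ to
$L^2(\Sp)$, as one sees by applying Hardy's inequality in $\R^3$ to functions
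$\chi(r)f(\omega)$. For $a\notin\mathcal A_0$ we have $|p|=d_a(0)\ge R$ and
\[
 d_a(\zeta\omega)^2=|p+\zeta\omega'|^2=|p|^2(1-\zeta\tau)(1-\zeta\bar\tau),
 \qquad|\tau|=|\omega'|/|p|\le1/R .
\]
So $U(\zeta)=\sum_{j\ge0}\zeta^jU_j$ extends holomorphically to $|\zeta|<R$, with
values in $L^\infty(\Sp)$.

By Hardy's inequality $V\psi\in L^2_\loc$, so $\psi\in W^{2,2}_\loc$. For $s<\ln R$,
the function $f(s)=\psi(e^s\,\cdot)|_\Sp$ satisfies
\begin{equation}\label{radial}
 f''+2\kappa f'-\mathcal L^2f=W(e^s)f .
\end{equation}
On $\mathcal H=W^{1,2}(\Sp)\times L^2(\Sp)$, with the norm given by
\[
 \|(f,h)\|^2=\|(\mathcal L^2+\kappa^2)^{1/2}f\|_{L^2}^2+\|h+\kappa f\|_{L^2}^2,
\]
define
\[
 A(f,h)=(h,\mathcal L^2f-2\kappa h),\qquad\mathcal W(\zeta)(f,h)=(0,W(\zeta)f).
\]
The domain of $A$ is $W^{2,2}(\Sp)\times W^{1,2}(\Sp)$. The operators
$\mathcal W(\zeta)$ are bounded and holomorphic in $|\zeta|<R$, and
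$\mathcal W(0)=0$.

If $Y$ is a spherical harmonic of degree $l$, then $(Y,mY)$ is an eigenvector of
$A$ with eigenvalue $m$, both for $m=l$ and for $m=-l-2\kappa$. In both cases
\begin{equation}\label{norm}
 |m+\kappa|=l+\kappa,\qquad\|(Y,mY)\|^2=2|m+\kappa|^2\|Y\|_{L^2}^2 .
\end{equation}
The eigenspaces are finite dimensional and mutually orthogonal, and they span
$\mathcal H$. So $A$ is self-adjoint with integer eigenvalues, and
$e^{2\pi iA}=1$.

The pair $y=(f,f')$ belongs to $W^{1,2}_\loc((-\infty,\ln R);\mathcal H)$. For almost
every $s$ it is differentiable, lies in the domain of $A$, and satisfies
\begin{equation}\label{system}
 y'(s)=\big(A+\mathcal W(e^s)\big)y(s).
\end{equation}
Since $\psi$ is Lipschitz near $0$, $y(s)$ stays bounded as $s\to-\infty$.

\subsection{The monodromy}
For $|\zeta|<R$ and $\theta\in\R$ let $T(\zeta,\theta)$ be the solution of
\begin{equation}\label{duh}
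 T(\zeta,\theta)=e^{i\theta A}
 +i\int_0^\theta e^{i(\theta-t)A}\,\mathcal W(\zeta e^{it})\,T(\zeta,t)\,dt .
\end{equation}
It is given by the Dyson series, which converges in norm, locally uniformly.
So $T$ is locally bounded and holomorphic in $\zeta$, and $T$ and
$\partial_\zeta T$ are strongly continuous in $(\zeta,\theta)$. Uniqueness for
\eqref{duh} gives
\begin{equation}\label{cocycle}
 T(\zeta,\theta+\tau)=T(\zeta e^{i\tau},\theta)\,T(\zeta,\tau).
\end{equation}
In particular $T(\zeta,\theta)$ is invertible. We define
\[
 K(\zeta)=T(\zeta,2\pi)-1 .
\]
This is holomorphic in $|\zeta|<R$, and $K(0)=0$.

\begin{lem}\label{cont}
The formula $y(s+i\theta)=T(e^s,\theta)y(s)$ extends $y$ holomorphically to the
half plane $\operatorname{Re}z<\ln R$, and $y(z+2\pi i)=(1+K(e^z))\,y(z)$.
\end{lem}
\begin{proof}
The extension is continuous, and it is locally absolutely continuous in $s$ for
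each $\theta$. Let $s$ be a point at which \eqref{system} holds, and put
$\zeta=e^s$. By \eqref{duh}, the derivative of $\tau\mapsto T(\zeta,\tau)y(s)$ at
$\tau=0$ is $i(A+\mathcal W(\zeta))y(s)=iy'(s)$. Apply \eqref{cocycle} to $y(s)$
and differentiate at $\tau=0$. This shows that $y(s+i\theta)$ is $C^1$ in
$\theta$, with
\[
 \partial_\theta\,y(s+i\theta)
 =i\zeta\,\partial_\zeta T(\zeta,\theta)y(s)+iT(\zeta,\theta)y'(s)
 =i\,\partial_s\,y(s+i\theta).
\]
These derivatives are locally integrable in $(s,\theta)$. Hence the
Cauchy--Riemann equation holds in the sense of distributions, and $y$ is
holomorphic. The last assertion follows from \eqref{cocycle}.
\end{proof}

\begin{lem}\label{mono}
For every $|\zeta|<R$, the operator $K(\zeta)$ is compact and its spectrum is
$\{0\}$.
\end{lem}
\begin{proof}
Summing the Dyson series from the other end gives
\[
 K(\zeta)=i\int_0^{2\pi}T(\zeta e^{it},2\pi-t)\,\mathcal W(\zeta e^{it})\,e^{itA}\,dt .
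\]
Let $y_0=\sum_m(Y_m,mY_m)$ be a finite sum of eigenvectors of $A$ with distinct
eigenvalues, all satisfying $|m+\kappa|\ge m_0>0$. We have
$|W(\zeta e^{it})|\le C(1+|v|)$. Using Parseval's identity in $t$, then
Lemma~\ref{harm} and \eqref{norm}, we find
\begin{align*}
 \|K(\zeta)y_0\|^2
 &\le C\int_0^{2\pi}\Big\|(1+|v|)\sum_me^{imt}Y_m\Big\|_{L^2}^2dt
 =2\pi C\sum_m\|(1+|v|)Y_m\|_{L^2}^2\\
 &\le C'\sum_m|m+\kappa|\,\|Y_m\|_{L^2}^2\le\frac{C'}{m_0}\|y_0\|^2 .
\end{align*}
Letting $m_0\to\infty$, we see that $K(\zeta)$ is a norm limit of operators of
finite rank.

Next, computing $T(\zeta,\theta+2\pi)$ in two ways from \eqref{cocycle} gives
\[
 K(\zeta e^{i\theta})=T(\zeta,\theta)\,K(\zeta)\,T(\zeta,\theta)^{-1}.
\]
So the spectrum of $K(\zeta)$ depends only on $|\zeta|$. Let $\nu\ne0$. The
operator $\nu-K(\zeta)$ is invertible at $\zeta=0$. By the analytic Fredholm
theorem \cite[Theorem VI.14]{RS}, the set of $\zeta$ at which it is not
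invertible is a discrete subset of the disc $|\zeta|<R$. This set is also a
union of circles of positive radius. It is therefore empty.
\end{proof}

\subsection{The expansion}
By Lemma~\ref{mono} we may define
$\Lambda(\zeta)=\frac1{2\pi i}\log(1+K(\zeta))$ by the Cauchy integral over the
fixed circle $|\nu|=\frac12$. Then $\Lambda$ is holomorphic in $|\zeta|<R$,
$\Lambda(0)=0$, and $e^{2\pi i\Lambda}=1+K$. By Lemma~\ref{cont}, the function
$e^{-z\Lambda(e^z)}y(z)$ has period $2\pi i$. So it equals $\mathbf a(e^z)$, with
$\mathbf a$ holomorphic in $0<|\zeta|<R$. As $\operatorname{Re}z\to-\infty$ with
$|\operatorname{Im}z|\le\pi$, the function $y(z)$ stays bounded and
$z\Lambda(e^z)\to0$. Hence the singularity of $\mathbf a$ at $0$ is removable.

Let $g(\zeta,w)$ be the first component of $e^{w\Lambda(\zeta)}\mathbf a(\zeta)$. It
is holomorphic on $\{|\zeta|<R\}\times\C$ with values in $W^{1,2}(\Sp)$, and
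\begin{equation}\label{g}
 \psi(r\,\cdot)=g(r,\ln r),\qquad
 g(\zeta,w)=\sum_{k\ge0}\zeta^kg_k(w),\qquad g_k(w)=\sum_{p=0}^kw^p\psi_{k,p}.
\end{equation}
The last sum stops at $p=k$ because $\Lambda(\zeta)^p=O(\zeta^p)$. It remains to
prove uniqueness, the restriction $p\le k/2$, and \eqref{coeff}.

\emph{Uniqueness.} Let $h(\zeta,w)=\sum\zeta^kh_k(w)$ be holomorphic on
$\{|\zeta|<R\}\times\C$, where $h_k$ is a polynomial of degree at most $k$. We
claim that $h=0$ if $h(e^s,s)=0$ for all $s<\ln R$. Otherwise let $h_k$ be the
first nonzero polynomial. Cauchy's estimates give
\[
 0=e^{-ks}h(e^s,s)=h_k(s)+O(e^s|s|^{k+1}),\qquad s\to-\infty,
\]
which is impossible. The claim shows that the coefficients in \eqref{series}
are unique.

Put $\mathsf D=\zeta\partial_\zeta+\partial_w$, so that
$\frac d{ds}g(e^s,s)=(\mathsf Dg)(e^s,s)$. By \eqref{radial}, the identity
\begin{equation}\label{geq}
 (\mathsf D^2+2\kappa\mathsf D-\mathcal L^2)g=W(\zeta)g
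\end{equation}
holds at the points $(e^s,s)$. Pairing with spherical harmonics and using the
claim, we conclude that it holds for all $(\zeta,w)$.

\emph{The powers of the logarithm.} Comparing powers of $\zeta$ in \eqref{geq}
gives Fock's recursion:
\begin{equation}\label{rec}
 \begin{gathered}
 (\partial_w+k-l)(\partial_w+k+l+2\kappa)\,\Pi_lg_k=\Pi_l\gamma_k,\\
 \gamma_k=vg_{k-1}+\sum_{j=0}^{k-2}U_jg_{k-2-j},\qquad\gamma_0=0 .
 \end{gathered}
\end{equation}
For $l\ne k$, the operator on the left preserves the degree of every nonzero
polynomial in $w$. For $l=k$, it annihilates constants and lowers every
positive degree by exactly one.

We show by induction that $\deg g_k\le k/2$ and that
$\psi_{2p,p}\in\operatorname{Ran}\Pi_{2p}$. For $k=0$ this follows from
$\gamma_0=0$. If $k=2p\ge2$, then $\deg\gamma_k\le p-1$. Hence $\deg g_k\le p$, and
only $\Pi_kg_k$ can have degree $p$. If $k=2p+1$, then $\deg\gamma_k\le p$, and the
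coefficient of $w^p$ in $\gamma_k$ is $v\psi_{2p,p}$. This function is even, so it
is annihilated by $\Pi_{2p+1}$. Thus $\Pi_k\gamma_k$ has no term $w^p$, and again
$\deg g_k\le p$.

\emph{The bound \eqref{coeff}.} Choose $\delta\in(0,1)$ with $(1+\delta)\rho<R$.
For $|\zeta|=\rho$ and $|w|=\sigma$ define, on the shell $1-\delta<r<1+\delta$,
\[
 u(r\omega)=g(\zeta r,w+\ln r)(\omega).
\]
These functions are bounded in $W^{1,2}$, uniformly in $(\zeta,w)$. Let
$F_0=\frac12\sum_{a\in\mathcal A_0}q_ad_a$, so that $\Delta F_0=v(\omega)/r$. By
\eqref{geq}, $\Delta u=(\zeta\Delta F_0+\zeta^2U(\zeta r))u$. As in \cite{HHO}, we
remove the singular term by putting $\hat u=e^{-\zeta F_0}u$. Then
\[
 \Delta\hat u+2\zeta\nabla F_0\cdot\nabla\hat u
 +\zeta^2\big(|\nabla F_0|^2-U(\zeta r)\big)\hat u=0 .
\]
The coefficients are uniformly bounded. Proposition~\ref{known}(i) now gives
\[
 \|g(\zeta,w)\|_{C^{0,1}(\Sp)}\le C,\qquad|\zeta|=\rho,\quad|w|=\sigma.
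\]
By Cauchy's formula, $\rho^k\sigma^p\psi_{k,p}$ is an average of unimodular
multiples of these functions. Closed balls of $C^{0,1}(\Sp)$ are convex and
closed in $L^2(\Sp)$, so \eqref{coeff} follows. Consequently \eqref{g} converges
uniformly on $\Sp$, and \eqref{series} holds at every point.\qed

\appendix
\section{Construction of $\F$ and $\Phi$}\label{appA}
Here we prove Lemma~\ref{constr}. Let $Q=\sum_a|q_a|$. In this appendix $C$
depends only on $n$.

\begin{lem}\label{solve}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. If
$|\beta|\le\varepsilon\mu$, $|c|\le\varepsilon\mu^2$ and $f\in L^\infty(\R^n)$, then
$(\mu^2-\Delta_\beta-c)u=f$ has exactly one bounded solution in $W^{1,2}_\loc$. It
satisfies $\|u\|_{C^{1,1/2}(\R^n)}<\infty$ and
\[
 \|u\|_\mu:=\|u\|_{L^\infty}+\mu^{-1}\|\nabla u\|_{L^\infty}
 \le C\mu^{-2}\|f\|_{L^\infty}.
\]
\end{lem}
\begin{proof}
By Proposition~\ref{known}(i) on unit balls, a bounded solution has finite
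$C^{1,1/2}(\R^n)$-norm. So the equation is equivalent to
$u=\mathcal R(f+\beta\cdot\nabla u+cu)$, where $\mathcal R=(\mu^2-\Delta)^{-1}$. The
kernel of $\mathcal R$ and its gradient are integrable, and scaling gives
$\|\mathcal Rf\|_\mu\le C\mu^{-2}\|f\|_{L^\infty}$. For small $\varepsilon$ the operator
$\mathcal R(\beta\cdot\nabla+c)$ has norm at most $\frac12$ with respect to
$\|\cdot\|_\mu$. Hence
$u=\sum_{j\ge0}(\mathcal R(\beta\cdot\nabla+c))^j\mathcal Rf$ is the unique solution.
\end{proof}

We take $\mu_0$ to be a large multiple of $Q$, depending on $n$. Let
$\vartheta(t)=(1-e^{-t})/t=\int_0^1e^{-ts}ds$ and
\[
 F=-\frac1\mu\sum_aq_a\vartheta(\mu d_a).
\]
The formula for the radial Laplacian in $\R^3$ gives $\Delta F=V+\mu^2F$. Moreover,
\[
 |F|\le Q/\mu,\qquad\nabla F=-\sum_aq_a\vartheta'(\mu d_a)\nabla d_a,
 \qquad|\nabla F|\le Q/2 .
\]
Since $\vartheta'(\mu d_a)$ is bounded and Lipschitz, $\nabla F\in\D$ by
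Lemma~\ref{module}.

Write $\F=e^F(1+w)$ and $c_0=|\nabla F|^2+\mu^2F$. The first equation in
\eqref{def} becomes
\[
 (\mu^2-\Delta-2\nabla F\cdot\nabla-c_0)w=\mu^2(e^{-F}-1)+c_0 .
\]
Both $c_0$ and the right hand side are bounded by $CQ\mu$. Lemma~\ref{solve}
gives a unique bounded solution, and $\|w\|_\mu\le CQ/\mu$. Therefore
$|\F-1|\le CQ/\mu\le\frac12$, and
\[
 b=2\nabla F+\frac{2\nabla w}{1+w},\qquad|b|\le CQ .
\]
The second term has finite $C^{0,1/2}(\R^n)$-norm, so $b\in\D$. The continuity of
$b-q_a\nabla d_a$ at the stated points follows from $\vartheta'(0)=-\frac12$. This
proves (i).

The product rule and $(H+\mu^2)\F=\mu^2$ give the second identity in (iii). By
that identity, the second equation in \eqref{def} is equivalent to
$\Delta_b\Phi=\mu^2\xi/\F$. In terms of $\xi$ this reads
\[
 \big(\mu^2-\Delta_b-\mu^2(1-\F^{-1})\big)\xi=b .
\]
As $\mu^2|1-\F^{-1}|\le CQ\mu$, Lemma~\ref{solve} applies to each component. It
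gives a unique bounded solution, and $|D\xi|\le CQ/\mu\le\frac12$.

Finally, $\Delta_b\xi=\mu^2\xi/\F-b\in\D$. Apply Theorem~\ref{abstract} on
$B(x,2)$, with a translate of a fixed cut-off which equals $1$ on $B(x,1)$. The
resulting bound is independent of $x$, and the sum at $x$ in the definition of
$\|\cdot\|_\D$ involves only values in $B(x,1)$. Hence $D^2\xi\in\D$.\qed

\section{A bound on spherical harmonics}\label{appB}
For a spherical harmonic of degree $l$, Hardy's inequality bounds the left hand
side below by a multiple of $(l+1)^2\|Y\|^2_{L^2}$. The compactness in
Lemma~\ref{mono} comes from the following improvement, which we deduce from the
textbook expectation value of $r^{-2}$ for the harmonic oscillator.

\begin{lem}\label{harm}
Write $x=(x',x'')\in\R^3\times\R^{n-3}$. Every spherical harmonic $Y$ of degree
$l$ satisfies
\[
 \int_\Sp\frac{|Y|^2}{|\omega'|^2}\,d\omega\le2(l+\kappa)\int_\Sp|Y|^2\,d\omega .
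\]
\end{lem}
\begin{proof}
We first show that every eigenfunction $u$ of $-\Delta+|x|^2$ in $L^2(\R^n)$
satisfies
\begin{equation}\label{oscill}
 \int|x'|^{-2}|u|^2\,dx\le2\int|u|^2\,dx .
\end{equation}
Expand $u$ in an orthonormal basis of Hermite functions of $x''$. Each
coefficient is an eigenfunction of the oscillator in $x'$, so it suffices to
treat $n=3$. In that case an eigenspace is spanned by functions
\[
 |x|^jL_k^{(\alpha)}(|x|^2)\,e^{-|x|^2/2}\,Y_j(\omega),\qquad\alpha=j+\tfrac12,
\]
with $2k+j$ fixed. Here $L_k^{(\alpha)}$ is a Laguerre polynomial and $Y_j$ is a
spherical harmonic of degree $j$. Different values of $j$ are orthogonal on
every sphere, and $j$ determines $k$. So it suffices to treat one such function.
From $L_k^{(\alpha)}=\sum_{i=0}^kL_i^{(\alpha-1)}$ and the orthogonality relations of
the Laguerre polynomials,
\begin{align*}
 \int_0^\infty L_k^{(\alpha)}(t)^2\,t^{\alpha-1}e^{-t}dt
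 &=\sum_{i=0}^k\frac{\Gamma(i+\alpha)}{i!}=\frac{\Gamma(k+\alpha+1)}{\alpha\,k!}\\
 &=\frac1\alpha\int_0^\infty L_k^{(\alpha)}(t)^2\,t^\alpha e^{-t}dt .
\end{align*}
Since $\alpha\ge\frac12$, this proves \eqref{oscill}.

Now apply \eqref{oscill} to $u=|x|^lY(\omega)e^{-|x|^2/2}$. The radial integrals
on the left and on the right are $\frac12\Gamma(l+\kappa)$ and
$\frac12\Gamma(l+\kappa+1)$, respectively. The lemma follows.
\end{proof}

\end{document}
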